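# On the Kobayashi conjecture in arbitrary projective varieties: a quadratic degree bound. Applications to the locus of non-hyperbolic hypersurfaces.

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a complex projective variety of dimension $n$, possibly singular, and let $A$ be a very ample line bundle on $X$. We prove that a general member of $|dA|$ is Kobayashi hyperbolic, with hyperbolically embedded complement, whenever $d\ge \kappa n^2$, where $\kappa$ is an absolute constant. The bounds previously available for arbitrary smooth $X$ were super-exponential in $n$. In a range of the same form, we obtain a Second Main Theorem truncated at level one, and a sharp bound for the codimension of the Zariski closure of the non-hyperbolic locus.

## Introduction.

This paper shows that general hypersurfaces of any polarized projective variety are hyperbolic once their degree exceeds a constant times the square of the dimension. We begin with conventions.

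Varieties are complex, reduced and irreducible, but not necessarily smooth. Line bundles are written additively, and $\mathbf P(W)$ is the space of lines in $W$. Throughout, $X$ is a projective variety of dimension $n\ge1$ and $A$ is a very ample line bundle on $X$, with which degrees of curves are measured. A hypersurface $H\in|dA|$ is identified with its support. *General* means "in a dense Zariski open subset". An *entire curve* is a non-constant holomorphic map defined on $\mathbb C$.

By Brody's theorem, $H$ is Kobayashi hyperbolic if and only if it contains no entire curve. By Green's theorem, if neither $H$ nor $X\setminus H$ contains an entire curve, then $X\setminus H$ is complete hyperbolic and hyperbolically embedded in $X$. Both statements hold for singular spaces [Kob98, §3.6]. Kobayashi conjectured in 1970 that general hypersurfaces of large degree in $\mathbf P^n$, and their complements, are hyperbolic. This is now known in every projective manifold, and we are concerned with the size of the degree.

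**Problem.** *Is there a polynomial $d(n)$ such that, for every $(X,A)$ of dimension $n$ and every $d\ge d(n)$, a general $H\in|dA|$ and its complement are hyperbolic?*

For arbitrary smooth $X$, the hyperbolicity of $H$ was proved by Brotbek [Bro17], and explicit bounds were given by Deng [Den16] and Demailly [Dem20]. Brotbek and Deng [BD19] treated complements, and proved a truncated Second Main Theorem, for
$$d\ge (n+2)^{n+3}(n+1)^{n+3}.$$
To our knowledge, all bounds known in this generality are super-exponential.

More is known for $X=\mathbf P^n$. Building on [Siu15], [DMR10] and [RY22], Bérczi and Kirwan [BK24] showed that generic hypersurfaces are hyperbolic for $d\ge16(2n-3)^3(10n-11)$. Guo, Hou and Xie [GHX26] recently reached the optimal linear degrees for large $n$, for *almost every* hypersurface in the sense of measure. As they point out, this does not by itself give the statement for very general hypersurfaces.

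These results do not answer the Problem. Restricting them from the embedding defined by $|A|$ gives a bound that depends on $h^0(X,A)$. Projecting first to a smaller space gives only special members of $|dA|$. Moreover, Siu's method moves jets with vector fields of low pole order, and no uniform bound on the pole order exists on an arbitrary $X$.

We answer the Problem affirmatively. The notation in item (3) is recalled in Section 1.3.

**Theorem 1.** *There is an absolute constant $\kappa$ such that, for every $(X,A)$ and every $d\ge\kappa n^2$, a general $H\in|dA|$ has the following properties:*

1. *$H$ is Kobayashi hyperbolic;*
2. *$X\setminus H$ is complete hyperbolic and hyperbolically embedded in $X$;*
3. *every entire curve $f\colon\mathbb C\to X$ satisfies*
$$\frac{d}{\kappa n}\,T_f(r)\le N^{[1]}_f(r,H)+S_f(r).$$

The constant $\kappa$ is effective but large. We do not reach a linear bound, which is the order of growth that one expects.

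The proof goes as follows. The $k$-jets of an entire curve, with $k$ proportional to $n$, lie in some subvariety $Z$ of a jet space. Nothing is known about $Z$ except its dimension. We apply holomorphic Morse inequalities over $Z$ itself, on the space of pairs (jet, equation). This produces so many sections that they cannot all vanish to high order in the directions where only the equation moves. No vector field on $X$ is needed, and so the result is uniform in $X$.

Several ingredients come from earlier work. The use of the bundle of equations vanishing on a subscheme goes back to Clemens, Ein and Voisin (see [Voi96]), and differentiation with respect to the equation goes back to Siu. Morse inequalities were brought into the subject by Demailly. Our compactification of jets is a variant of the Wronskian constructions of [Bro17] and [BD19]. The count of monomials weighted by Harder–Narasimhan slopes is in the style of Faltings and Wüstholz [FW94]. Lower bounds for heights of quotients of the space of equations also play a central part in [GHX26].

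The argument also measures the exceptional set, which gives our second main result.

**Theorem 2.** *There is an absolute constant $\kappa'$ such that, for every $(X,A)$ and every $d\ge\kappa' n^2$:*

1. *the Zariski closure of the set of non-hyperbolic $H\in|dA|$ has codimension at least $d-2n+3$;*
2. *the Zariski closure of the set of $H$ whose complement is not hyperbolically embedded has codimension at least $d-2n$.*

*For $(\mathbf P^n,\mathcal O(1))$ with $n\ge2$, both bounds are attained, and the hypersurfaces containing a line form the only component of codimension $d-2n+3$ in (1).*

For $\mathbf P^n$ with $n$ large, [GHX26] shows that the two exceptional sets have real Hausdorff codimensions $2(d-2n+3)$ and $2(d-2n)$. Theorem 2 concerns their Zariski closures.

### Organization of the paper.

Section 1 collects the results that we quote, on volumes (1.1), slopes (1.2) and Nevanlinna theory (1.3).

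Section 2 proves an inequality for curves lying in zero loci of sections of a vector bundle. It is stated in 2.1. A volume is estimated in 2.2 and 2.3, the estimate is transferred to fibres in 2.4, and the inequality is deduced in 2.5.

Section 3 applies this inequality to jets. The jet space is built in 3.1, and the relevant slopes are bounded in 3.2. A positivity statement follows in 3.3. It is applied to entire curves in 3.4, and Theorem 1 is proved in 3.5.

Section 4 proves Theorem 2. Appendix A contains elementary Gaussian estimates.

## 1. Preliminaries.

### 1.1. Volumes of line bundles.

Let $P$ be a connected projective manifold of dimension $\nu$, let $L$ be a $\mathbb Q$-line bundle on $P$, and let $\alpha$ be the Chern form of a smooth metric on $L$. The integer $m$ is always taken sufficiently divisible. For a connected submanifold $P'$ of dimension $b$, set
$$\operatorname{vol}_{P|P'}(L)=\limsup_{m\to\infty}\frac{b!}{m^b}\dim\operatorname{Im}\big(H^0(P,mL)\to H^0(P',mL)\big),$$
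and write $\operatorname{vol}(L)$ when $P'=P$.

**Theorem 1.1.1** (Demailly [Dem85]). *Let $P_{\le1}$ be the set where $\alpha$ has at most one negative eigenvalue. Then*
$$h^0(P,mL)-h^1(P,mL)\ge\frac{m^\nu}{\nu!}\int_{P_{\le1}}\alpha^\nu-o(m^\nu).$$

Such a bound can be carried through a deformation.

**Lemma 1.1.2.** *Let $(P_t)_{t\in\mathbb A^1}$ be a smooth projective family, with a line bundle $L$ on its total space. Then $h^0(P_0,L)\ge h^0(P_1,L)-h^1(P_1,L)$.*

*Proof.* The cohomology of the fibres is computed by a complex $\mathcal F^0\xrightarrow{\partial^0}\mathcal F^1\xrightarrow{\partial^1}\cdots$ of vector bundles on $\mathbb A^1$. We have
$$h^0=\operatorname{rk}\mathcal F^0-\operatorname{rk}\partial^0_t,\qquad h^0-h^1=\operatorname{rk}\mathcal F^0-\operatorname{rk}\mathcal F^1+\operatorname{rk}\partial^1_t.$$
For general $t$, the first number is minimal and the second is maximal. ∎

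**Theorem 1.1.3** (Berman, Hisamoto). *Suppose that $L$ is big. There is a closed set $\mathcal D\subset P$ on which $\alpha\ge0$, such that*
$$\operatorname{vol}(L)=\int_{\mathcal D}\alpha^\nu,\qquad \operatorname{vol}_{P|P'}(L)\ge\int_{\mathcal D\cap P'}\alpha^b$$
*for every connected $b$-dimensional submanifold $P'$ not contained in the augmented base locus $\mathbb B_+(L)\subsetneq P$.*

*Proof.* Let $u$ be the largest non-positive $\alpha$-plurisubharmonic function, and put $\mathcal D=\{u=0\}$. By [Ber09, Theorem 1.1, Corollary 1.3, Proposition 3.1], $\mathcal D$ is closed, $\alpha\ge0$ on $\mathcal D$, the first formula holds, and $u$ is locally $C^{1,1}$ outside $\mathbb B_+(L)$. By [His12, Theorem 1.3],
$$\operatorname{vol}_{P|P'}(L)=\int_{P'\setminus\mathbb B_+(L)}(\alpha+dd^cu|_{P'})^b.$$
The integrand is non-negative, and the Hessian of a $C^{1,1}$ function vanishes almost everywhere on its zero set. ∎

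**Theorem 1.1.4** ([BDPP13, Theorem 0.2]). *If $L$ is not pseudo-effective, then $P$ is covered by a family of curves whose general member $C$ is irreducible and satisfies $L\cdot C<0$.*

### 1.2. Slopes of vector bundles on curves.

Let $\mathcal E$ be a vector bundle on a smooth connected projective curve. Its *slopes* $w_1\ge w_2\ge\cdots$ are the slopes of its Harder–Narasimhan quotients, each repeated as many times as the rank of that quotient. The smallest is $\mu_{\min}(\mathcal E)$. We use three standard facts, valid in characteristic zero (see [HL10, §§1.3, 2.3, 3.1]).

- **(S1)** Every coherent quotient $\mathcal G$ of $\mathcal E$ satisfies $\deg\mathcal G\ge\mu_{\min}(\mathcal E)\operatorname{rk}\mathcal G$. Moreover, $\mu_{\min}$ is additive in tensor products.
- **(S2)** Let $(y_i)$ be a basis of a fibre $\mathcal E_x$ adapted to the filtration, with $y_i$ corresponding to $w_i$. The image at $x$ of a morphism from a line bundle of degree $\mu$ to $\operatorname{Sym}^m\mathcal E$ involves only monomials $y^\gamma$ with $\sum w_i\gamma_i\ge\mu$.
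- **(S3)** In a family of curves with a vector bundle, after shrinking the base, the slopes are constant and the filtrations come from a filtration by subbundles.

### 1.3. Nevanlinna theory.

The reference is [NW14]. We write $T_f(r,L)$ for the characteristic function of a holomorphic map $f$ from $\mathbb C$ to a projective variety, with respect to a line bundle $L$.

For $f\colon\mathbb C\to X$, put $T_f(r)=T_f(r,A)$. Let $N_f^{[k]}(r,H)$ be the counting function of $f^*H$ with multiplicities truncated at $k$. Let $S_f(r)$ denote any term that is $O(\log^+T_f(r)+\log r)$ outside a set of finite measure.

- **(N1)** If $L$ has a section not vanishing identically on $f$, then $T_f(r,L)\ge -O(1)$.
- **(N2)** Suppose that $L$ is generated by finitely many sections whose pull-backs are proportional to a non-zero tuple $(\Phi_i)$ of meromorphic functions. Then $T_f(r,L)$ is at most the mean of $\log\max|\Phi_i|$ on $\{|t|=r\}$, plus the counting function of any effective divisor bounding all their poles, plus $O(1)$.
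- **(N3)** Let $u_0,\dots,u_k$ be non-zero entire functions whose ratios have characteristic $O(T_f(r))$. Put
$$\mathcal W(u_0,\dots,u_k)=\det\big(u_i^{(l)}/u_i\big)_{0\le i,l\le k}.$$
Then the mean of $\log^+|\mathcal W|$ on $\{|t|=r\}$ is $S_f(r)$.

Fact (N3), which goes back to Cartan, follows from the lemma on the logarithmic derivative, since $\mathcal W$ is unchanged when every $u_i$ is divided by $u_0$.

## 2. Curves in the zero loci of sections of a vector bundle.

### 2.1. Setting and statement.

Fix a rational number $0<\varepsilon<1/2$. Choose $K(\varepsilon)$ so that, for all $n\ge1$ and $k\ge K(\varepsilon)n$,
$$e^{-3k}+2\cdot27^ne^{-\varepsilon^2k/64}\le\tfrac14(\varepsilon/2)^n,\qquad \sqrt2\,3^ke^{-3k/2}<\tfrac13(\varepsilon/2)^n.\tag{1}$$
This is possible because $\log3<3/2$. Fix such a $k$, and consider the following data:

- a connected projective manifold $Z$ of dimension $D$, with $1\le D\le k^2$;
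- a globally generated vector bundle $E$ of rank $k$ on $Z$;
- a line bundle $\Lambda$ such that $\Lambda-\det E$ is globally generated;
- a globally generated line bundle $B$ of Iitaka dimension at most $n$, such that $\Lambda+B$ is big;
- a finite-dimensional vector space $W$ and a surjection $\varphi\colon W\otimes\mathcal O_Z\to Q:=E\otimes B$.

Let $M=\ker\varphi$. Then $\mathbf P(M)\subset Z\times\mathbf P(W)$ is the universal zero locus.

Let $V$ be a variety mapping to $\mathbf P(M)$. A *covering family of vertical curves* of $V$ is a smooth projective family $\mathcal C$ of connected curves over a smooth variety, with a dominant morphism $\mathcal C\to V$, such that each curve is sent to a point of $\mathbf P(W)$.

**Theorem 2.1.1.** *Let $V\subset\mathbf P(M)$ be a closed subvariety of codimension $c$ dominating $Z$. Let $C$ be a general member of a covering family of vertical curves of $V$, and let $w_1\ge w_2\ge\cdots$ be the slopes of $M^*|_C$. Then*
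$$(1-\varepsilon)^4k\,(B\cdot C)\le\frac{20k}{\varepsilon^2}\,(\Lambda\cdot C)+\frac{w_1+\cdots+w_c}{1-\varepsilon}+\frac{3k}{\varepsilon}\,w_1.$$

The slopes $w_i$ are non-negative, because $M^*$ is globally generated. No invariant of $Z$ enters the statement apart from the bound on $D$. The proof occupies the rest of Section 2.

### 2.2. Curvature of the universal zero locus.

Put $U_E=H^0(Z,E)$ and $U_B=H^0(Z,B)$, and choose Hermitian norms on $W$, $U_E$ and $U_B$. Form the orthogonal sum
$$\widehat W=W\oplus(U_E\otimes U_B)\oplus\mathbb C^{b'}.$$
Let $\varphi_0\colon\widehat W\otimes\mathcal O_Z\to Q$ be $\varphi$ on the first summand and zero on the others. Let $\varphi_1$ be evaluation on the second summand and zero on the others.

The map $\varphi_t=(1-t)\varphi_0+t\varphi_1$ is surjective for every $t\in\mathbb C$. Denote its kernel by $M_t$, and the rank of $M_t$ by $b+1$. The manifolds $P_t=\mathbf P(M_t)$ form a smooth projective family. We will take $b'$, and hence $b$, large.

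Let $h$ denote the hyperplane class of $\mathbf P(\widehat W)$, and also its Fubini–Study form. We identify real $(1,1)$-forms with Hermitian forms, in such a way that $h$ at a unit vector $u$ is the squared norm on $u^\perp$.

Let $t\in\{0,1\}$, and give $Q$ the quotient metric defined by $\varphi_t$. For $g\in M_{t,\xi}$, the section $\varphi_t(g)$ vanishes at $\xi\in Z$. It therefore has a well-defined derivative
$$\nabla g\colon T_\xi Z\to Q_\xi,$$
which is linear in $g$.

At a point $(\xi,[u])$ with $|u|=1$, the tangent space of $P_t$ consists of the pairs $(v,w)$ with $w\perp u$ and $\varphi_{t,\xi}(w)=-\nabla u(v)$. Let $w'$ be the orthogonal projection of $w$ to $M_{t,\xi}$. Then $(v,w')$ identifies this tangent space with $T_\xi Z\oplus(M_{t,\xi}\cap u^\perp)$, and
$$h=|\nabla u(v)|^2+|w'|^2.$$

Set
$$\theta=\frac{\varepsilon^2}{20k},\qquad s=\theta(b+1),\qquad\beta=(1-\varepsilon)^4\theta k,\qquad g=\sqrt{b+1}\,u.$$
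For a real $(1,1)$-form $\alpha$ on $Z$, the form $\alpha+sh$ is the direct sum of $\alpha+\theta|\nabla g|^2$ and the positive form $s|w'|^2$. Hence, for a measurable set $\mathcal A\subset P_t$,
$$\int_{\mathcal A}(\alpha+sh)^{D+b}=\binom{D+b}{b}s^b\int_Z\mathbb E_b\Big[\mathbf 1_{\mathcal A}\,(\alpha+\theta|\nabla g|^2)^D\Big].\tag{2}$$
Here $\mathbb E_b$ is the mean over the sphere of radius $\sqrt{b+1}$ in $M_{t,\xi}$.

Let $\mathbb E$ be the mean for the standard Gaussian measure on $M_{t,\xi}$. The map $\nabla g$ does not depend on the component of $g$ in $\mathbb C^{b'}$. Lemma A.1(4) therefore applies to functions of $(\xi,\nabla g)$. If such a function has polynomial growth, uniformly in $\xi$, then $\int_Z\mathbb E_b\to\int_Z\mathbb E$ as $b\to\infty$. If it is non-negative, then $\mathbb E_b\le2\mathbb E$ for large $b$.

Let $\Theta_E$ and $\omega$ be the Chern forms of $\det E$ and $B$ for the quotient metrics from $U_E$ and $U_B$. They are pulled back from Grassmannians. Explicitly, $\Theta_E(v)=\sum_i|\nabla e_i(v)|^2$, where $(e_i)$ is an orthonormal basis of the sections in $U_E$ vanishing at $\xi$. The same formula with $U_B$ gives $\omega$, which has rank at most $n$ everywhere. Choose a Chern form $\Theta\ge\Theta_E$ for $\Lambda$.

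For $t\in\{0,1\}$, consider the non-negative form of top degree
$$\Delta_t(g)=(\Theta+\beta\omega+\theta|\nabla g|^2)^D.$$
By the Cauchy–Binet formula, its coefficient is a sum of squared moduli of minors, in which at most $k$ rows depend on $g$. Lemma A.1(1) gives
$$(\mathbb E\Delta_t^2)^{1/2}\le3^k\,\mathbb E\Delta_t.\tag{3}$$

The intersection number $(\Lambda+\beta B+sh)^{D+b}$ is the same on $P_0$ and on $P_1$. Letting $b\to\infty$ in (2), we obtain
$$J:=\int_Z\mathbb E\Delta_0=\int_Z\mathbb E\Delta_1\ge(\Lambda+\beta B)^D>0.\tag{4}$$

### 2.3. A lower bound for the volume.

We look for sections of the negatively twisted $\mathbb Q$-line bundle
$$L=\Lambda-\beta B+sh$$
on $P_0$. The Morse integral is computed on $P_1$, where the contributions of $E$ and $B$ to $\nabla g$ are independent.

Take $t=1$, fix $\xi$, and put $R=\Theta+\theta|\nabla g|^2$. Let $\chi(g)=(R-\beta\omega)^D$ if $R-\beta\omega$ has at most one negative eigenvalue, and let $\chi(g)=0$ otherwise.

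**Lemma 2.3.1.** *At every point of $Z$, one has $\mathbb E\chi\ge\frac12(\varepsilon/2)^n\,\mathbb E\Delta_1$.*

*Proof.* Write $U_E=U_E'\oplus E_\xi$ and $U_B=U_B'\oplus B_\xi$ orthogonally, where the primes denote the sections vanishing at $\xi$. The elements of $U_E'\otimes U_B'$ vanish to second order at $\xi$. The components of $g$ in $U_E'\otimes B_\xi$ and in $E_\xi\otimes U_B'$ thus give a decomposition
$$\nabla g=G+\Xi\pi$$
with the following properties:

- $G$ is a Gaussian linear map with $\mathbb E|Gv|^2=\Theta_E(v)$;
- $\pi\colon T_\xi Z\to\mathbb C^{n'}$ is a fixed linear map with $n'\le n$ and $|\pi v|^2=\omega(v)$;
- $\Xi$ is a standard Gaussian $k\times n'$ matrix, independent of $G$.

View $G$ as a map on $T_\xi Z/\ker\Theta_E$, with the norm $\Theta_E$, and let $q$ be its squared Hilbert–Schmidt norm. Then $q$ is a Hermitian form in the component $g'\in U_E'\otimes B_\xi$ of $g$. Its trace is $\operatorname{rk}\Theta_E\le k^2$. If $|g'|=1$, then $G$ has operator norm at most $1$ and rank at most $k$, so the eigenvalues of $q$ are at most $k$. By Lemma A.1(2), the event $\mathcal A_1=\{q>20k^2\}$ has probability at most $e^{-9k}$. The Cauchy–Schwarz inequality and (3) give
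$$\mathbb E[\mathbf 1_{\mathcal A_1}\Delta_1]\le3^ke^{-9k/2}\,\mathbb E\Delta_1\le e^{-3k}\,\mathbb E\Delta_1.\tag{5}$$

Outside $\mathcal A_1$, let $\Pi$ be the orthogonal projection of $Q_\xi$ onto the sum of the eigenspaces of $GG^*$ with eigenvalue at most $20k/\varepsilon$. Its rank $k'$ is at least $(1-\varepsilon)k$, and
$$|\Pi Gv|^2\le(20k/\varepsilon)\,\Theta(v).$$
Let $\mathcal A_2$ be the event that $\mathcal A_1$ fails and $|\Pi\Xi x|^2<(1-\varepsilon)k'|x|^2$ for some $x$.

For fixed $G$, the matrix $\Pi\Xi$ is standard Gaussian of size $k'\times n'$. Also, for fixed $G$, the minors defining $\Delta_1$ have degree at most $n$ in $\Xi$, because in a suitable basis of $T_\xi Z$ at most $n$ columns involve $\Xi$. Apply Lemma A.1(1) and (3) conditionally on $G$, and use $k'\ge k/2$. This gives
$$\mathbb E[\mathbf 1_{\mathcal A_2}\Delta_1]\le2\cdot27^ne^{-\varepsilon^2k/64}\,\mathbb E\Delta_1.\tag{6}$$

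Outside $\mathcal A_1\cup\mathcal A_2$, the inequality $|x+y|^2\ge(1-\varepsilon)|x|^2-|y|^2/\varepsilon$ yields
$$\theta|\nabla g(v)|^2\ge\theta(1-\varepsilon)|\Pi\Xi\pi v|^2-\frac\theta\varepsilon|\Pi Gv|^2\ge(1-\varepsilon)^3\theta k\,\omega(v)-\Theta(v).$$
In other words, $\beta\omega\le(1-\varepsilon)R$. It follows that
$$R-\beta\omega\ge\tfrac\varepsilon2(R+\beta\omega).$$
The forms $R\pm\beta\omega$ differ by a form of rank at most $n$. So $\chi\ge(\varepsilon/2)^n\Delta_1$ outside $\mathcal A_1\cup\mathcal A_2$.

For every $g$ we have $-(R+\beta\omega)\le R-\beta\omega\le R+\beta\omega$, and hence $\chi\ge-\Delta_1$. Therefore
$$\mathbb E\chi\ge(\varepsilon/2)^n\,\mathbb E\Delta_1-2\,\mathbb E[\mathbf 1_{\mathcal A_1\cup\mathcal A_2}\Delta_1].$$
We conclude by (5), (6) and (1). ∎

**Proposition 2.3.2.** *For large $b$, the volume of $L$ on $P_0$ satisfies*
$$\operatorname{vol}(L)\ge\tfrac13(\varepsilon/2)^n\binom{D+b}{b}s^bJ.$$

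*Proof.* Apply Theorem 1.1.1 on $P_1$ to the form $\Theta-\beta\omega+sh$. By (2), the Morse integral is $\binom{D+b}{b}s^b\int_Z\mathbb E_b\chi$. As $b\to\infty$, the last integral tends to $\int_Z\mathbb E\chi\ge\frac12(\varepsilon/2)^nJ$. Lemma 1.1.2, applied to each $mL$, carries the bound to $P_0$. ∎

### 2.4. Restriction to the fibres.

From now on write $P=P_0$, and let $P_\xi\simeq\mathbf P^b$ be its fibre over $\xi\in Z$.

**Proposition 2.4.1.** *For large $b$, the set of $\xi$ such that $\operatorname{vol}_{P|P_\xi}(L)\ge e^{-3k}s^b$ is Zariski dense in $Z$.*

*Proof.* The bundle $L$ is big by Proposition 2.3.2. Let $\mathcal D$ be given by Theorem 1.1.3 for the form $\Theta-\beta\omega+sh$, and put $\eta(\xi)=\int_{\mathcal D\cap P_\xi}h^b$. On $\mathcal D$ we have
$$0\le\Theta-\beta\omega+sh\le\Theta+\beta\omega+sh.$$
Suppose that $\eta<e^{-3k}$ almost everywhere. Then (2), the Cauchy–Schwarz inequality, (3) and (4) give
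$$\frac{\operatorname{vol}(L)}{\binom{D+b}{b}s^b}\le\int_Z\mathbb E_b[\mathbf 1_{\mathcal D}\Delta_0]\le e^{-3k/2}\int_Z(2\,\mathbb E\Delta_0^2)^{1/2}\le\sqrt2\,3^ke^{-3k/2}J.$$
By (1), this contradicts Proposition 2.3.2. So $\eta\ge e^{-3k}$ on a set of positive measure.

The fibres contained in $\mathbb B_+(L)$ lie over a proper algebraic subset of $Z$. For the other fibres, Theorem 1.1.3 gives $\operatorname{vol}_{P|P_\xi}(L)\ge s^b\eta(\xi)$. ∎

### 2.5. Proof of the inequality.

The next lemma says that a weighted vanishing condition, imposed along a submanifold of codimension $c$, can be counted using only $c$ of the weights.

**Lemma 2.5.1.** *Let $w_1\ge\cdots\ge w_{b+1}\ge0$ and $\mu$ be real numbers, and let $\Omega\subset\mathbf P^b$ be a locally closed complex submanifold of codimension $c$. Suppose given, holomorphically in $x\in\Omega$, a basis $(e_i(x))$ of $\mathbb C^{b+1}$ and a representative $\hat x$ of $x$ lying in the span of those $e_i(x)$ with $w_i=0$.*

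*Let $\mathcal S$ be a space of forms of degree $m$ which, in the coordinates given by each of these bases, involve only monomials $y^\gamma$ with $\sum w_i\gamma_i\ge\mu$. Then*
$$\dim\mathcal S\le\#\{\gamma\in\mathbb N^b:\ |\gamma|\le m,\ w_1\gamma_1+\cdots+w_c\gamma_c\ge\mu\}.$$

*Proof.* Fix $x_0\in\Omega$ and local coordinates $z$ on $\Omega$ centred at $x_0$. Choose $i_1<\cdots<i_c$ so that the vectors $e_{i_l}(x_0)$ give a basis of the normal space of $\Omega$. Then
$$(y,z)\longmapsto\Big[\hat x(z)+\sum_{l=1}^cy_l\,e_{i_l}(x(z))\Big]$$
defines local coordinates on $\mathbf P^b$ at $x_0$.

Evaluate an element of $\mathcal S$ on the vector in brackets. The resulting power series involves only monomials $y^\gamma z^{\gamma'}$ with $\sum_lw_{i_l}\gamma_l\ge\mu$. Since $w_l\ge w_{i_l}$, these monomials satisfy $\sum_lw_l\gamma_l\ge\mu$.

A non-zero form of degree $m$ vanishes to order at most $m$ at $x_0$. So an element of $\mathcal S$ is determined by the terms of degree at most $m$ of its series. ∎

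*Proof of Theorem 2.1.1.* Put $\mu=(\beta B-\Lambda)\cdot C$. The claim is that
$$\frac\mu\theta\le\frac{w_1+\cdots+w_c}{1-\varepsilon}+\frac{3k}\varepsilon w_1,\tag{7}$$
so we may assume $\mu>0$.

Fix $b$ as in Proposition 2.4.1. Replace $V$ by the closure in $P$ of the set of points $(\xi,[F+F'])$, where $(\xi,[F])\in V$ and $F'$ lies in the last two summands of $\widehat W$. Enlarge the family of curves in the same way, keeping $F+F'$ constant on each curve. This changes neither $c$ nor $\mu$, and only appends zeros to the list of slopes.

Shrink the family as in (S3). By generic smoothness, there is a dense open set $V^\circ\subset V$ which is smooth over $Z$, and near each point of which $\mathcal C\to V$ has a local holomorphic section. Choose $\xi$ in the image of $V^\circ$ with $\operatorname{vol}_{P|P_\xi}(L)\ge e^{-3k}s^b$. Let $\Omega$ be a small open piece of $V^\circ\cap P_\xi$. It has codimension $c$ in $P_\xi$.

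A local section attaches to each $x\in\Omega$ a curve $C_x$ through $x$. We thereby get a filtration of $M_{0,\xi}^*$ depending holomorphically on $x$. Choose an adapted basis holomorphically, and let $(e_i(x))$ be the dual basis. As $C_x$ is vertical, a representative $\hat x$ is a constant section of $M_0|_{C_x}$. The corresponding map $M_0^*|_{C_x}\to\mathcal O_{C_x}$ kills the part of positive slope. So $\hat x$ lies in the span of the $e_i(x)$ with $w_i=0$.

A section of $mL$ is a morphism $\mathcal O_Z(m(\beta B-\Lambda))\to\operatorname{Sym}^{ms}M_0^*$. Pull it back to $C_x$ and apply (S2). We see that the image of $H^0(P,mL)$ in $H^0(P_\xi,mL)$ satisfies the hypothesis of Lemma 2.5.1, with degree $ms$ and threshold $m\mu$. Divide the resulting bound by $(ms)^b/b!$ and let $m\to\infty$. This gives
$$e^{-3k}\le\operatorname{Prob}\Big((b+1)\sum_{i=1}^cw_i\tau_i\ge\frac\mu\theta\Big),$$
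where $\tau$ is uniform on the simplex $\{\tau\in\mathbb R_{\ge0}^{b+1}:\sum\tau_i=1\}$. In particular $w_1>0$.

Write $\tau_i=\rho_i/\sum_l\rho_l$, where the $\rho_i$ are independent exponential variables of mean $1$. The sum $\sum_l\rho_l$ is independent of $\tau$, so $(b+1)\tau_i=\mathbb E[\rho_i\mid\tau]$. Put $z=\varepsilon/w_1$. The inequalities of Markov and Jensen give
$$e^{-3k}\le e^{-z\mu/\theta}\prod_{i=1}^c\frac1{1-zw_i}\le\exp\Big(-\frac{z\mu}\theta+\frac{z(w_1+\cdots+w_c)}{1-\varepsilon}\Big).$$
Taking logarithms yields (7). ∎

## 3. Hyperbolicity of general hypersurfaces.

Fix an integer $p\ge0$. We study entire curves that are not contained in an algebraic curve of degree at most $p$. Theorem 1 uses $p=0$, where this condition is empty, and Theorem 2 uses $p=1$.

Put
$$\delta=2p^2+1,\qquad j=\sum_{l=0}^p(\delta+1-l),\qquad\sigma=\frac\delta{j-1}.$$
Then $1/\sigma=p+1-\frac{p(p-1)}{2\delta}\ge\max(1,p+\frac34)$. So we can choose a rational $0<\varepsilon<1/2$ with
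$$(1-\varepsilon)^4-\frac{(\sigma+\varepsilon)(p+\frac12)}{1-\varepsilon}\ge2\varepsilon.\tag{8}$$
Choose an integer $K\ge\max(K(\varepsilon),j/\varepsilon)$. All these numbers depend only on $p$. Finally, put $k=Kn$ and $\lambda=\varepsilon^3d/25$, and assume that
$$d\ge850\,\delta k^2/\varepsilon^3.\tag{9}$$
In particular $j\le\varepsilon k$, $k\ge4n$ and $\lambda\ge34k^2$.

### 3.1. A compactification of the space of jets.

Embed $X$ in $\mathbf P^N$ by $|A|$. Put
$$S_m=H^0(\mathbf P^N,\mathcal O(m)),\qquad W=H^0(X,dA),\qquad B=(d-2k)A.$$
The restriction map $S_d\to W$ need not be surjective.

Let $\mathcal J$ be the restriction to $X$ of the bundle of $k$-jets of sections of $\mathcal O_{\mathbf P^N}(d)$. For $G\in S_k$ and $0\ne\ell\in S_1$, all derivatives of $G\ell^{d-k}$ of order at most $k$ are divisible by $\ell^{d-2k}$. Hence
$$\psi(G,\ell)=\frac{\operatorname{jet}^k(G\ell^{d-k})}{\ell^{d-2k}}$$
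is a regular section of $\mathcal J(-B)$, depending polynomially on $(G,\ell)$. These sections generate $\mathcal J(-B)$: at a point where $\ell\neq0$, it suffices to let $G$ vary.

Let $\mathrm{Fl}\to X$ be the flag bundle of successive quotients $\mathcal J\to Q^+\to Q$ of ranks $k+1$ and $k$. On $\mathrm{Fl}$, put
$$E^+=Q^+(-B),\qquad E=Q(-B),\qquad\Lambda=\det E^++\det E.$$
The sections $\psi(G,\ell)$ generate $E^+$ and $E$. They embed $\mathrm{Fl}$ in the product of $X$ and two Grassmannians, so $\Lambda+A$ is ample.

Fix a finite partition of $X$ into smooth locally closed strata. Call a subscheme $\zeta\simeq\operatorname{Spec}\mathbb C[t]/(t^{k+1})$ of a stratum *admissible* if its subscheme of length $j$ imposes $j$ independent conditions on $S_\delta$. Let $Y^\circ\subset\mathrm{Fl}$ be the set of flags with $Q^+=H^0(\zeta,\mathcal O(d))$ for some admissible $\zeta$, the further quotient $Q$ being arbitrary.

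The set $Y^\circ$ is constructible. Let $Y$ be its closure, with the reduced structure. Parametrized $k$-jets in a stratum depend on at most $n(k+1)$ parameters, so
$$\dim Y\le n(k+1)+k\le k^2.$$

Given $F\in W$, lift it locally to $\mathbf P^N$, take its $k$-jet, and project to $Q$. The result does not depend on the lift at points of $Y^\circ$, and hence at all points of $Y$. This defines a map
$$\varphi\colon W\otimes\mathcal O_Y\to Q,$$
which is already surjective on the image of $S_d$. Put $M=\ker\varphi$ and
$$\mathcal U=\mathbf P(M)\subset Y\times\mathbf P(W).$$

### 3.2. Bounding the slopes of the kernel bundle.

**Lemma 3.2.1.** *Let $C\to Y$ be a morphism from a smooth connected projective curve, sending general points to $Y^\circ$, with $a=A\cdot C>0$. Then, for $q\le\operatorname{rk}M$, the slopes of $M^*|_C$ satisfy*
$$w_1+\cdots+w_q\le\big(q(\sigma+\varepsilon)k+(\delta+1)k^2\big)a+\Lambda\cdot C.$$

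*Proof.* All bundles are pulled back to $C$. Let $\mathcal K_m$ be the kernel of $S_m\otimes\mathcal O_C\to\mathcal O_C(mA)$. It has degree $-ma$, and its subsheaves have non-positive degree. So each of its quotients has degree at least $-ma$. In particular, $\mu_{\min}(\mathcal K_1)\ge-a$.

Let $I\subset\mathcal K_\delta$ be the step of the Harder–Narasimhan filtration formed by the slopes $\ge-\sigma a$. The quotient $\mathcal K_\delta/I$ has degree at least $-\delta a$, and all its slopes are below $-\sigma a$. Its rank is therefore less than $\delta/\sigma=j-1$. Thus $I$ has corank at most $j-1$ in $S_\delta\otimes\mathcal O_C$.

At a general point of $C$, let $\zeta$ be the corresponding admissible scheme. Let $\mathfrak m$ be the maximal ideal of $\mathcal O_\zeta$, and let $\mathfrak a$ be the ideal generated by the fibre of $I$. The forms in $S_\delta$ vanishing on the subscheme of length $j$ have codimension $j$, so they cannot contain that fibre. Hence
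$$\mathfrak m^{j-1}\subset\mathfrak a\subset\mathfrak m.\tag{10}$$

Let $M'\subset M$ be a subbundle of corank $q$, and put $\mathcal R=(W\otimes\mathcal O_C)/M'$. This bundle has rank $k+q$ and surjects onto $Q$. Using multiplication of forms, define subsheaves of $\mathcal R$ by
$$\mathcal R_i=\operatorname{Im}\big(\operatorname{Sym}^iI\otimes S_{d-i\delta}\big)\qquad(0\le i\le k+1),$$
$$\mathcal R_i'=\mathcal R_{i+1}+\operatorname{Im}\big(\operatorname{Sym}^iI\otimes\operatorname{Sym}^{j-1}\mathcal K_1\otimes S_{d-i\delta-j+1}\big)\qquad(0\le i\le k).$$
They form a filtration
$$\mathcal R\supset\mathcal R_0\supset\mathcal R_0'\supset\mathcal R_1\supset\cdots\supset\mathcal R_k'\supset\mathcal R_{k+1}\supset0.$$

Call the graded pieces $\mathcal R/\mathcal R_0$, $\mathcal R_i'/\mathcal R_{i+1}$ and $\mathcal R_{k+1}$ *low*. Each is a quotient of a bundle with
$$\mu_{\min}\ge-(k\sigma+j)a\ge-(\sigma+\varepsilon)ka.$$

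Call the pieces $\mathcal R_i/\mathcal R_i'$ *high*. With $m=d-i\delta$, such a piece is a quotient of
$$\operatorname{Sym}^iI\otimes\big((S_m\otimes\mathcal O_C)/\mathcal K_1^{j-1}S_{m-j+1}\big).$$
The second factor is filtered by the bundles $\operatorname{Sym}^l\mathcal K_1\otimes\mathcal O_C((m-l)A)$ with $0\le l\le j-2$. Since $i,l\le k$ and $\sigma\le1$, the tensor product has
$$\mu_{\min}\ge(d-(\delta+3)k)a\ge0.$$

Now push the filtration to $Q$, at a general point of $C$. Since $d-i\delta\ge k$, the space $S_{d-i\delta}$ surjects onto $\mathcal O_\zeta(d-i\delta)$. So $\mathcal R_i$ has the same image in $Q$ as $\mathfrak a^i\mathcal O_\zeta(d)$. By (10), $\mathcal R_i'$ and $\mathcal R_{i+1}$ have the same image, and $\mathcal R_{k+1}$ has image zero. Also, $\mathcal R_0$ surjects onto $Q$.

The low pieces therefore contribute nothing to the rank of $Q$, and the high pieces of $\mathcal R$ have total rank at least $k$. By (S1),
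$$\deg\mathcal R\ge k(d-(\delta+3)k)a-q(\sigma+\varepsilon)ka.$$
On the other hand,
$$\deg Q=k(d-2k)a+\deg E\le k(d-2k)a+\Lambda\cdot C.$$

The subbundle $(M/M')^*\subset M^*$ has degree $\deg Q-\deg\mathcal R$, which is thus at most the stated bound. This proves the lemma when $q$ is the rank of a step of the Harder–Narasimhan filtration of $M^*$, including $q=0$. Between two consecutive such ranks, both sides are affine in $q$. ∎

### 3.3. Positivity outside a small set of equations.

**Proposition 3.3.1.** *Let $V\subset\mathcal U$ be a closed subvariety in which the points over $Y^\circ$ are dense. Suppose that its image in $\mathbf P(W)$ has codimension less than $(p+\frac12)d$. Then, on some resolution $\widetilde V$ of $V$, the line bundle*
$$m\big(2\Lambda-(\lambda-1)A\big)+m'h$$
*has a non-zero section for some $m,m'>0$. Here $h$ is the hyperplane class of $\mathbf P(W)$.*

*Proof.* Let $Z$ be a resolution of the image of $V$ in $Y$. If $Z$ is a point, the statement is clear. Otherwise, the pull-backs of $E$, $\Lambda$, $B$ and $\varphi$ to $Z$ satisfy the assumptions of Section 2.1. Indeed, $B$ comes from $X$, and $\Lambda+B$ is ample on $Y$.

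Let $V'\subset\mathbf P(M|_Z)$ be the strict transform of $V$, and let $\widetilde V$ be a resolution of $V'$. The codimension of $V'$ is
$$c=\dim Z+\dim\mathbf P(W)-k-\dim V\le k^2+(p+\tfrac12)d.$$

Suppose that $\widetilde V$ has a covering family of vertical curves with $(\Lambda-\lambda A)\cdot C<0$. Then $a=A\cdot C>0$, because $\Lambda$ is nef. Both Theorem 2.1.1 and Lemma 3.2.1 apply to a general member of the family. Combining them and dividing by $ka$, we get
$$(1-\varepsilon)^4(d-2k)\le\frac{20\lambda}{\varepsilon^2}+\frac{c(\sigma+\varepsilon)+(\delta+1)k+\lambda/k}{1-\varepsilon}+\frac3\varepsilon\big((\sigma+\varepsilon)k+(\delta+1)k^2+\lambda\big).$$
The terms containing $\lambda$ add up to at most $25\lambda/\varepsilon^2=\varepsilon d$. Inserting the bound on $c$ and using (8), we find
$$2\varepsilon d\le\varepsilon d+(4\delta+13)k^2/\varepsilon.$$
This contradicts (9).

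The irreducible vertical curves on which $\Lambda-\lambda A$ is negative are parametrized by countably many varieties. None of these families dominates $\widetilde V$, since normalizing and shrinking it would give a covering family as above. These curves therefore lie in a countable union of proper closed subsets of $\widetilde V$.

Let $[F]$ be a very general point of the image of $V$ in $\mathbf P(W)$. The fibre $\widetilde V_F$ is smooth, and none of its components lies in one of those subsets. By Theorem 1.1.4, $\Lambda-\lambda A$ is pseudo-effective on each component. The bundle $\Lambda+A$ is big there, since each component is generically finite over its image in $Y$. So their sum $2\Lambda-(\lambda-1)A$ is big, and some multiple of it has a non-zero section on $\widetilde V_F$. If the fibre is finite, the last assertion is trivial.

At a very general point, base change holds for all multiples at once. Hence the direct image of this multiple on $\mathbf P(W)$ is non-zero. It acquires a non-zero section after twisting by $\mathcal O(m')$ for large $m'$. ∎

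**Corollary 3.3.2.** *There is a closed algebraic set $\Sigma_p\subset\mathbf P(W)$, of codimension at least $(p+\frac12)d$, with the following property. Let $[F]\notin\Sigma_p$, and let $\tilde f\colon\mathbb C\to Y$ be holomorphic. Suppose that $(\tilde f,[F])$ takes values in $\mathcal U$, and that $\tilde f(t)\in Y^\circ$ outside a discrete set. Then*
$$(\lambda-1)\,T_{\tilde f}(r,A)\le2\,T_{\tilde f}(r,\Lambda)+O(1).$$

*Proof.* By Noetherian induction on closed subsets $V\subset\mathcal U$, we prove the statement for those maps $(\tilde f,[F])$ whose image lies in $V$. The image has irreducible Zariski closure, so we may assume that $V$ is irreducible.

If the points over $Y^\circ$ are not dense in $V$, replace $V$ by their closure. If the image of $V$ in $\mathbf P(W)$ has codimension at least $(p+\frac12)d$, take that image as the exceptional set.

In the remaining case, apply Proposition 3.3.1. Let $V_1\subsetneq V$ be a closed set containing the image of the zeros of the section, such that $\widetilde V\to V$ is an isomorphism over $V\setminus V_1$. Maps with image in $V_1$ are covered by the induction hypothesis. The others lift to $\widetilde V$. For them, (N1) gives the inequality, because $h$ is trivial along the lift. ∎

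### 3.4. Lifting entire curves.

**Lemma 3.4.1.** *Let $f\colon\mathbb C\to X$ be an entire curve not contained in an algebraic curve of degree at most $p$, and let $H=\{F=0\}\in|dA|$. Then $f$ has a lift $\tilde f\colon\mathbb C\to Y$ such that $(\tilde f,[F])$ takes values in $\mathcal U$, $\tilde f(t)\in Y^\circ$ outside a discrete set, and*
$$T_{\tilde f}(r,\Lambda)\le4k(k+1)\,T_f(r)+N_f^{[k]}(r,H)+S_f(r).$$
*If $f(\mathbb C)\subset H$, the counting function is omitted.*

*Proof.* Let $\Gamma$ be the Zariski closure of $f(\mathbb C)$. For general linear forms $x_0,x_1,x_2$, the $j$ monomials of degree $\delta$ in these forms having degree at most $p$ in $x_2$ are linearly independent on $\Gamma$. If $\dim\Gamma\ge2$, this holds because the three forms are algebraically independent on $\Gamma$. If $\Gamma$ is a curve, it holds because $x_2/x_0$ has degree $\deg\Gamma>p$ over $\mathbb C(x_1/x_0)$.

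Choose a lift $\mathbf f\colon\mathbb C\to\mathbb C^{N+1}\setminus\{0\}$ of $f$. It trivializes $f^*A$, so each section $G$ of a multiple of $A$ gives an entire function $G(\mathbf f)$. Outside a discrete set of $t$, the following hold:

- $f$ is an immersion at $t$;
- $f$ maps a neighbourhood of $t$ into the stratum containing the generic point of $\Gamma$;
- the Wronskian of the $j$ monomials above, evaluated on $\mathbf f$, does not vanish at $t$.

For such $t$, the $k$-jet of $f$ defines an admissible scheme $\zeta_t$. Taking the derivatives of order at most $k$ at $t$ identifies $Q^+=H^0(\zeta_t,\mathcal O(d))$ with $\mathbb C^{k+1}$.

Choose finitely many pairs $(G_i,\ell_i)_{i\ge1}$, with $G_i(\mathbf f)\not\equiv0$ and $\ell_i(\mathbf f)\not\equiv0$, such that the sections $\psi(G_i,\ell_i)$ span the same space as all the $\psi(G,\ell)$. This is possible because the two conditions hold on a dense set of pairs. Put
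$$u_i=(G_i\ell_i^{d-k})(\mathbf f),\qquad v_i=(G_i\ell_i^k)(\mathbf f).$$
The image of $\psi(G_i,\ell_i)$ in $\mathbb C^{k+1}$ is the vector $\big(v_iu_i^{(l)}/u_i\big)_{0\le l\le k}$, whose entries are entire.

Put $u_0=F(\mathbf f)$ if this function is non-zero, and $u_0=u_1$ otherwise. Where $u_0(t)\ne0$, let $Q$ be the quotient of $Q^+$ by the vector $(u_0^{(l)}(t))_l$. In both cases $F$ maps to zero in $Q$. This defines $\tilde f$ outside a discrete set.

The Plücker coordinates of $E^+$ and of $E$ along $\tilde f$ are proportional, respectively, to the tuples
$$v_{i_0}\cdots v_{i_k}\,\mathcal W(u_{i_0},\dots,u_{i_k}),\qquad v_{i_1}\cdots v_{i_k}\,\mathcal W(u_0,u_{i_1},\dots,u_{i_k}),$$
with all indices $i_l\ge1$. These functions are meromorphic, so $\tilde f$ extends holomorphically to $\mathbb C$. By continuity, $(\tilde f,[F])$ takes values in $\mathcal U$.

The first tuple is entire. The second has poles of order at most $\min(k,\operatorname{ord}_tu_0)$ at each $t$. When $u_0=u_1$, we multiply it by $v_1$, which makes it entire. Finally, $|v_i|\le O(1)\|\mathbf f\|^{2k}$, and each coordinate contains at most $k+1$ factors $v_i$. The estimate now follows from (N2) and (N3). ∎

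### 3.5. Proof of the quadratic bound.

Let $H\notin\Sigma_p$, and let $f$ be as in Lemma 3.4.1. That lemma and Corollary 3.3.2 give
$$\big(\lambda-1-8k(k+1)\big)\,T_f(r)\le2N_f^{[k]}(r,H)+S_f(r).$$
Since $1+8k(k+1)\le17k^2\le\lambda/2$, it follows that
$$\frac{\varepsilon^3d}{100}\,T_f(r)\le N_f^{[k]}(r,H)+S_f(r).\tag{11}$$

Suppose that $f$ lies in $H$ or avoids $H$. The same is then true of $f\circ\exp$, whose image has the same Zariski closure. For this curve, (11) holds without the counting term. This is impossible, because $f\circ\exp$ is not rational and so $\log r=o(T_{f\circ\exp}(r))$.

Finally, $N_f^{[k]}\le Kn\,N_f^{[1]}$. Setting $\kappa_p=850\,\delta K^2/\varepsilon^3$, we have proved the following.

**Theorem 3.5.1.** *For each integer $p\ge0$ there is a constant $\kappa_p$, depending only on $p$, with the following property. For every $(X,A)$ and every $d\ge\kappa_pn^2$, there is a closed algebraic set $\Sigma_p\subset|dA|$ of codimension at least $(p+\frac12)d$ such that, for $H\notin\Sigma_p$:*

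1. *every entire curve in $H$ or in $X\setminus H$ lies in an algebraic curve of degree at most $p$;*
2. *every entire curve $f\colon\mathbb C\to X$ that lies in no such curve satisfies*
$$\frac d{\kappa_pn}\,T_f(r)\le N_f^{[1]}(r,H)+S_f(r).$$

For $p=0$, item (1) says that neither $H$ nor $X\setminus H$ contains an entire curve. With the theorems of Brody and Green, this proves Theorem 1, with $\kappa=\kappa_0$.

**Remark 3.5.2.** The coefficient $p+\frac12$ cannot be replaced by a number larger than $p+1$. Indeed, containing a given rational curve of degree $p+1$ in $\mathbf P^n$ imposes at most $(p+1)d+1$ conditions.

## 4. The locus of non-hyperbolic hypersurfaces.

We prove Theorem 2, with $\kappa'=\kappa_1$. The set $\Sigma_1$ has codimension at least $3d/2$, which exceeds $d-2n+3$. For $H\notin\Sigma_1$, every entire curve in $H$ or in $X\setminus H$ lies in a line of $X$. It remains to study lines.

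### 4.1. The lower bounds.

A line is determined by two of its points, so the lines of $X$ form a projective scheme of dimension at most $2n-2$. For each line, the restriction map from $W$ to the $(d+1)$-dimensional space of binary forms of degree $d$ is surjective. The hypersurfaces containing a line therefore form a closed set $\mathcal L$ of codimension at least
$$d+1-(2n-2)=d-2n+3.$$
Every $H\notin\mathcal L\cup\Sigma_1$ is hyperbolic. This proves item (1).

The binary forms with at most two distinct roots, together with $0$, form a closed cone of dimension $3$. So the hypersurfaces that contain a line, or meet some line in at most two points, form a closed set $\mathcal L'$ of codimension at least
$$d-2-(2n-2)=d-2n.$$
If $H\notin\mathcal L'\cup\Sigma_1$, then $H$ contains no entire curve, and by Picard's theorem neither does $X\setminus H$. Green's theorem then gives item (2).

### 4.2. The case of projective space.

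Let $X=\mathbf P^n$ with $n\ge2$. For $F_0=0$ or $F_0=x_0^{d-1}x_1$, consider
$$F=F_0+\sum_{i=2}^nx_i\,x_0^{2i-4}x_1^{d-2i+3}.$$
Write the lines near $\{x_2=\cdots=x_n=0\}$ as graphs $x_i=\ell_i(x_0,x_1)$. Restricting $F$ to them defines a map to the space of binary forms, with value $F_0$ at the origin. Its differential at the origin is injective, with image spanned by the monomials $x_0^lx_1^{d-l}$ for $0\le l\le2n-3$.

Take $F_0=0$. The given line is then isolated among the lines contained in $\{F=0\}$. The incidence variety of lines in hypersurfaces is irreducible, so it is generically finite over $\mathcal L$. Hence $\mathcal L$ is irreducible of codimension exactly $d-2n+3$. The closure of the non-hyperbolic locus contains $\mathcal L$ and is contained in $\mathcal L\cup\Sigma_1$. So $\mathcal L$ is its only component of that codimension.

Take now $F_0=x_0^{d-1}x_1$. The forms with root multiplicities $(d-1,1)$ make up a smooth threefold. Its tangent space at $F_0$ is spanned by $x_0^d$, $x_0^{d-1}x_1$ and $x_0^{d-2}x_1^2$, and meets the image of the differential only in $0$. The given line is therefore isolated among the lines meeting $\{F=0\}$ with these multiplicities.

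As before, the hypersurfaces admitting such a line form a constructible set of codimension exactly $d-2n$. Their complements contain a copy of $\mathbb C^*$, so they are not hyperbolic. This completes the proof of Theorem 2. ∎

## Appendix A.

A standard Gaussian vector in a Hermitian space of dimension $\nu$ has density $\pi^{-\nu}e^{-|g|^2}$. The following estimates are standard. We give the derivations to fix the constants.

**Lemma A.1.** *Let $g$ be a standard Gaussian vector, and let $0<\varepsilon<1$.*

1. *If $\Delta=\sum|f_i|^2$, where the $f_i$ are polynomials in $g$ of degree at most $m$, then $(\mathbb E\Delta^2)^{1/2}\le3^m\,\mathbb E\Delta$.*
2. *If $q\ge0$ is a Hermitian form with trace at most $k^2$ and eigenvalues at most $k$, then $\operatorname{Prob}(q(g)>20k^2)\le e^{-9k}$.*
3. *Let $\Xi$ be a standard Gaussian $k'\times n'$ matrix. The probability that $|\Xi x|^2<(1-\varepsilon)k'|x|^2$ for some $x$ is at most $2\cdot81^{n'}e^{-\varepsilon^2k'/16}$.*
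4. *Fix $\nu$, and project the uniform probability measure on the sphere of radius $\sqrt{b+1}$ in $\mathbb C^{b+1}$ to $\mathbb C^\nu$. The density of the projection with respect to the Gaussian measure tends to $1$ pointwise as $b\to\infty$, and is at most $2$ for large $b$.*

*Proof.* (1) Gaussian hypercontractivity gives $\|f_i\|_4\le3^{m/2}\|f_i\|_2$ (see [Jan97, Chapter 5]). Hence
$$\|\Delta\|_2\le\sum\|f_i\|_4^2\le3^m\,\mathbb E\Delta.$$

(2) Let $q_i$ be the eigenvalues of $q$. Then
$$\mathbb E\,e^{q/2k}=\prod_i(1-q_i/2k)^{-1}\le e^{\sum q_i/k}\le e^k.$$
Now apply Markov's inequality.

(3) The unit sphere of $\mathbb C^{n'}$ has a $\frac14$-net with at most $81^{n'}$ points. The norm of a Hermitian operator is at most twice the maximum modulus of its quadratic form on this net.

For a unit vector $x$, the variable $|\Xi x|^2$ is a sum of $k'$ independent exponential variables of mean $1$. By Chernoff's bound, it differs from $k'$ by more than $\varepsilon k'/2$ with probability at most $2e^{-\varepsilon^2k'/16}$. So, outside an event of the stated probability, $\|\Xi^*\Xi-k'\,\mathrm{Id}\|\le\varepsilon k'$.

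(4) With $y=|g|^2$, the density is
$$\frac{b!}{(b-\nu)!\,(b+1)^\nu}\Big(1-\frac y{b+1}\Big)_+^{b-\nu}e^y.$$
It tends to $1$ for each fixed $y$. Its maximum is attained at $y=\nu+1$, which does not depend on $b$. ∎
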